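\documentclass[a4paper,10pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\mfS}{\mathfrak{S}}
\newcommand{\mfm}{\mathfrak{m}}
\newcommand{\mfa}{\mathfrak{a}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\vphi}{\varphi}
\newcommand{\e}{\varepsilon}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\ho}{\mathbin{\widehat{\otimes}}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Triangular lifting theorem for torsion crystalline representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every torsion crystalline representation of a $p$-adic field with Hodge-Tate weights in $[0,r]$ comes from a crystalline representation, with weights in the same interval, on which inertia acts by triangular matrices. To this end we show that every crystalline representation can be deformed to a sum of induced characters after a direct summand is added. There is no restriction on $p$, on $r$ or on the ramification.
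\end{abstract}

\section{Introduction}

Let $p$ be any prime number and $r\ge 0$ an integer. Let $K$ be a finite extension of $\Q_p$ with ramification index $e$ and absolute Galois group $G_K$. A finite $\Z_p$-representation of $G_K$ is {\it torsion crystalline with Hodge-Tate weights in $[0,r]$} if it is a quotient of a stable lattice in a crystalline $\Q_p$-representation with Hodge-Tate weights in $[0,r]$. (The cyclotomic character has weight $1$.) Much is known about these representations when $r\le 1$ or $er<p-1$. In the latter range Ozeki \cite{Oz} proved that they are determined by their restriction to a Kummer tower, which is the torsion analogue of a theorem of Kisin \cite{Ki1}. He also showed by examples that this fails for large $r$. For large $r$ it is hard even to produce or to deform crystalline lattices, because a small perturbation of a crystalline Kisin module is in general not crystalline.

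One class of crystalline representations can be written down for all $K$ and $r$. We call a crystalline $\Q_p$-representation $V$ {\it diagonal} if $V\otimes\overline{\Q}_p$ becomes a direct sum of characters over a finite unramified extension of $K$. We call it {\it triangular} if it is a successive extension of diagonal ones, or equivalently if inertia stabilizes a full flag in $V\otimes\overline{\Q}_p$. Diagonal representations are given by Lubin-Tate theory, their extensions by the Bloch-Kato groups $H^1_f$, and triangular representations have solvable image. Our main theorem says that modulo powers of $p$ there is nothing else.

\begin{theorem}
\label{Main}
Every torsion crystalline representation of $G_K$ with Hodge-Tate weights in $[0,r]$ is a quotient of a stable lattice in a triangular crystalline representation of $G_K$ with Hodge-Tate weights in $[0,r]$.
\end{theorem}

We deduce this from a theorem on the connected components of spaces of crystalline representations. By a {\it family} we mean a continuous homomorphism $G_K\to GL_n(\Z_p[\![t]\!])$ whose fibres at all $t\in p\Z_p$ are crystalline with weights in $[0,r]$. Let $\sim$ be the smallest equivalence relation on isomorphism classes of crystalline $\Q_p$-representations with weights in $[0,r]$ for which the fibres of any family at $t=0$ and $t=p$ are equivalent.

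\begin{theorem}
\label{Conn}
For every crystalline representation $V$ of $G_K$ with Hodge-Tate weights in $[0,r]$, there exist a crystalline representation $V'$ and a diagonal representation $C$ of $G_K$, both with Hodge-Tate weights in $[0,r]$, such that $V\oplus V'\sim C$.
\end{theorem}

The essential point in Theorem \ref{Main} is that the interval does not grow. If the weights are allowed to depend on the representation, then every torsion representation is a quotient of a crystalline lattice (Gao-Liu \cite{GL}), and every mod $p$ representation even has a crystalline lift of the same dimension (Emerton-Gee \cite{EG}). Triangular lifts with controlled weights were constructed for mod $p$ representations in the Fontaine-Laffaille range \cite{GHLS}, and, under further hypotheses, for weights in $[0,p]$ (\cite{GLS}, \cite{Ba}). Those lifts have the same dimension as the given representation. We allow the dimension to grow and give no bound for it.

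Theorem \ref{Conn} should be compared with the question of \cite{BLGGT} whether crystalline representations are potentially diagonalizable, that is, whether they can be deformed to a sum of characters after a finite extension of $K$. Positive answers include the ordinary and Fontaine-Laffaille cases, the two-dimensional Barsotti-Tate case, and recently the case of dimension three and weights $(2,1,0)$ for $p\ge 5$; see \cite{BLL} and the references there. We do not answer that question. We add a summand instead of enlarging $K$, and obtain a result for all dimensions and weights over $K$ itself. The summand is necessary, and it may have to involve weights which do not occur in $V$ (Proposition \ref{Ex}).

Our proof uses the description of crystalline lattices as prismatic $F$-crystals by Bhatt and Scholze \cite{BS}. A Kisin module can be presented by equations $E^{j_a}m_a=\sum_b g_{ab}\vphi(m_b)$. In Section 3 we attach a crystalline lattice to an {\it arbitrary} matrix $(g_{ab})$, by adding to each equation a universal term which makes crystallinity automatic. These lattices vary in families with $(g_{ab})$, and the added terms contribute only weights smaller than $r$. In Section 4 this allows us to argue by induction on $r$. An example is given in Section 5, and a descent statement is proved in the appendix.

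\section{Preliminaries}

Let $k$ be the residue field of $K$ and $W=W(k)$. Fix a uniformizer $\pi$ with Eisenstein polynomial $E=E(u)$. Put $\mfS=W[\![u]\!]$, with the Frobenius $\vphi(u)=u^p$. We write $\delta(x)=(\vphi(x)-x^p)/p$.

Let $B$ be the coproduct of two copies of the prism $(\mfS,(E))$ over $\cO_K$, with variables $u$ and $v$ (see \cite{DL}, Section 2). It is the $(p,u)$-adic completion of the ring generated over $W[\![u,v]\!]$ by the elements $\delta^i(\xi)$, $i\ge 0$, where $\xi=(u-v)/E(v)$. The element $\eta=E(u)/E(v)$ is a unit of $B$, and $(p,u)B=(p,v)B$. If $n=\sum a_ip^i$ with $0\le a_i<p$, put $\xi_n=\prod_i\delta^i(\xi)^{a_i}$. Then $B$ is topologically free over $W[\![v]\!]$ with basis $(\xi_n)_{n\ge 0}$: every element is uniquely a sum $\sum c_n\xi_n$ with $c_n\to 0$ in $W[\![v]\!]$ (\cite{AKN}, Section 3; \cite{Ts}). By symmetry, $B$ is also topologically free over $W[\![u]\!]$. We always regard $B$ as an $\mfS$-module through $u$.

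Let $R$ be one of $\F_p$, $\Z_p$ and $\Z_p[\![t]\!]$. A subscript $R$ denotes the completed tensor product with $R$ over $\Z_p$, and $\vphi$ acts trivially on $R$. Let $\mfm$ be the maximal ideal of $\mfS_R$.

A {\it crystal} over $R$ is a finite free $\mfS_R$-module $X$ with a descent datum over $B_R$. We write the datum as a map
\[
\e\colon X\to X\otimes_{\mfS_R}B_R,\qquad \e(a(u)x)=\e(x)a(v),
\]
which is the identity on the diagonal $B_R\to\mfS_R$ and satisfies the cocycle condition. Maps compatible with $\e$, and elements with $\e(x)=x\otimes 1$, are called {\it horizontal}. A crystal is {\it trivial} if it has a horizontal basis. The {\it coefficients} of $x\in X$ are the elements $(\ell\otimes 1)\e(x)\in B_R$ with $\ell\in X^{\vee}$. If $X$ is a crystal, so are $\vphi^*X$ and $E^{-j}X$.

Put $\cD=\Hom_{\mfS}(B,\mfS)$. An element $d\in\cD$ acts $R$-linearly on any crystal by $dx=(1\otimes d)\e(x)$. These operators include the multiplications by elements of $\mfS$, and they are closed under composition by the cocycle condition. Since $B$ is topologically free, a submodule is stable under $\e$ if and only if it is stable under $\cD$. In particular, a free $\cD$-stable submodule of a crystal is a crystal.

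\begin{definition}
An {\it $F$-crystal of height $\le r$} is a crystal $M$ with an injective horizontal map $\vphi^*M\to M$ whose cokernel is killed by $E^r$. We identify $\vphi^*M\subset M\subset E^{-r}\vphi^*M$. We call $M$ a {\it lattice} if $R=\Z_p$, and a {\it mod $p$ $F$-crystal} if $R=\F_p$. We call $M$ {\it nilpotent} if $\vphi$ is nilpotent on $M/\mfm M$, or equivalently if $\vphi^n(M)\to 0$ $\mfm$-adically. We put
\[
M^-=M\cap E^{1-r}\vphi^*M .
\]
\end{definition}

Unless another bound is given, $F$-crystals have height $\le r$. Let $T(M)$ be the dual of the \'etale realization of $M$. This is an exact contravariant functor to representations of $G_K$. For a lattice we put $V(M)=T(M)[1/p]$. Let $G_\infty$ be the absolute Galois group of $K(\pi^{1/p^\infty})$, for a compatible system of roots of $\pi$.

\begin{theorem}[\cite{BS}, Theorem 5.6, Corollary 3.8 and Section 7; \cite{Ki1}]
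\label{BSK}
$(1)$ The functor $T$ is an anti-equivalence between lattices of height $\le r$ and stable $\Z_p$-lattices in crystalline representations with Hodge-Tate weights in $[0,r]$. The $\vphi$-module $M$ is the Kisin module of $T(M)$. If $h_i$ are the Hodge-Tate weights of $V(M)$, then $(M/\vphi^*M)[1/p]\simeq\bigoplus_i\mfS[1/p]/E^{h_i}$.

\noindent
$(2)$ \'Etale $\vphi$-modules over $k(\!(u)\!)$ with a $\vphi$-compatible descent datum over $(B/p)[1/u]$ are equivalent to $\F_p$-representations of $G_K$. Forgetting the descent datum corresponds to restriction to $G_\infty$.
\end{theorem}

We record four consequences.

\smallskip
\noindent
(A) For a lattice $M$, the module $M/M^-\subset E^{-r}\vphi^*M/E^{1-r}\vphi^*M$ is free over $\cO_K=\mfS/E$. Its rank is the multiplicity of the weight $r$ in $V(M)$.

\smallskip
\noindent
(B) Let $M$ be an $F$-crystal over $\Z_p[\![t]\!]$. For each distinguished polynomial $q(t)$, the \'etale realization of the lattice $M/qM$ is free over $\Z_p[t]/q$, by exactness and a count of ranks. Passing to the limit and dualizing, we obtain a family. Hence $V(M/tM)\sim V(M/(t-p)M)$.

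\smallskip
\noindent
(C) The group $G_\infty$ surjects onto the tame quotient of $G_K$. So a map of $\vphi$-modules between two mod $p$ $F$-crystals whose representations are tamely ramified is horizontal.

\smallskip
\noindent
(D) Let $\cO$ be the ring of integers of a finite extension of $\Q_p$ containing all conjugates of $K$, with uniformizer $\varpi$ and residue field $\F$. Let $\kappa$ and $\tau$ run over the embeddings of $\cO_K$ and $W$ into $\cO$. Given integers $h_\kappa\in[0,r]$ and $c_\tau\in\cO^\times$, the module
\begin{equation}
\label{rankone}
\bigoplus_\tau\cO[\![u]\!]y_\tau,\qquad
\vphi(y_{\tau\circ\vphi})=c_\tau\prod_{\kappa|_W=\tau}(u-\kappa(\pi))^{h_\kappa}\,y_\tau
\end{equation}
is the Kisin module of a crystalline character, namely an unramified twist of a product of conjugates of a Lubin-Tate character. So it is a lattice whose representation is diagonal.

\section{Lattices defined by Frobenius equations}

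In this section $r\ge 1$. We begin by describing Frobenius pull-backs of crystals modulo powers of $E$. Let $A\subset B$ be the subring generated by $W[\![u]\!]$ and $W[\![v]\!]$; it is stable under $\delta$. Give $\delta^i(\xi)$ the weight $p^i$, and let $B_n$ be the $A$-span of the monomials in the $\delta^i(\xi)$ of weight $\le n$. Let $P_j$ be the image in $B/E^j$ of the $A$-span of $\vphi(B)$.

\begin{lemma}
\label{ring}
$(1)$ We have $E(v)^nB_n\subset A\,\vphi(B_{\lfloor n/p\rfloor})$.

\noindent
$(2)$ The module $P_j$ is generated over $W[\![v]\!]$ by the $E(v)^n\xi_n$ with $n<j$. In particular, it is a direct summand of $B/E^j$ as a $W$-module.
\end{lemma}

\begin{proof}
Put $f_n=E(v)^{p^n}\delta^n(\xi)$ and $\theta_n=\vphi(\delta^n(\xi))$, so that $\delta(\theta_n)=\theta_{n+1}$. (Similar elements are used in \cite{AKN} to describe the Nygaard filtration.) The rule $\delta(ab)=a^p\delta(b)+\delta(a)\vphi(b)$ gives
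\[
f_0=u-v,\qquad f_{n+1}=\delta(f_n)-\delta(E(v)^{p^n})\,\theta_n .
\]
Give $\theta_i$ the weight $p^i$. Since $\delta$ multiplies weights by at most $p$, induction shows that $f_{n+1}$ is a polynomial over $A$ in $\theta_0,\dots,\theta_n$ of weight $\le p^n$. This proves (1).

The same induction gives $f_{n+1}\in\lambda_n\theta_n+A[\theta_0,\dots,\theta_{n-1}]$, where $\lambda_0=-\delta(E(v))$ and $\lambda_n=\vphi(\lambda_{n-1})-\delta(E(v)^{p^n})$. Now $\delta(E(v))$ is a unit of $W[\![v]\!]$, while $\delta(E(v)^m)\in(p,v)$ for $m\ge 2$. So every $\lambda_n$ is a unit, and the rings $A[f_0,f_1,\dots]$ and $A[\theta_0,\theta_1,\dots]$ coincide. Call this ring $A_1$.

Modulo $E^j$ we have $A=W[\![v]\!][f_0]$, and almost all monomials in the $f_i$ vanish. So the image of $A_1$ in $B/E^j$ is finite over $W[\![v]\!]$, hence closed. Since $\vphi(B)$ lies in the closure of $A_1$, this image is $P_j$. Finally,
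\[
f_n^p=E(v)^{p^{n+1}}\theta_n-pf_{n+1}\in(p,E(v))A_1 .
\]
By Nakayama's lemma, $P_j$ is generated by the monomials in the $f_i$ with all exponents less than $p$. These are the $E(v)^n\xi_n$.
\end{proof}

For any crystal $X$, the coefficients of elements of $\vphi^*X$ are, modulo $E^j$, $R$-linear combinations of elements of $P_j$. For $j=1$ we have $P_1=\cO_K$, and restriction to the diagonal shows that $\e(x)\equiv x\otimes 1$ modulo $E$ for $x\in\vphi^*X$. Therefore
\begin{equation}
\label{char}
\text{$d\in\cD$ acts on $E^{-j}\vphi^*X/E^{1-j}\vphi^*X$ by the scalar $\chi_j(d):=d(\eta^j)\bmod E$.}
\end{equation}
Put $I=\ker(\chi_r\colon\cD\to\cO_K)$. Then $E\in I$ and $\cD=I+\mfS$. For an $F$-crystal $M$ put
\[
M^\circ=IM+\vphi^*M .
\]
By \eqref{char} we have $EM\subset M^\circ\subset M^-$, and $\cD$ acts on $M/M^\circ$ through $\chi_r$. A surjection $M\to M'$ induces a surjection $M^\circ\to M'^\circ$. The corresponding statement for $M^-$ is false in general.

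A {\it chain of height $\le h$} is a sequence $J_0,\dots,J_n$ of crystals over $\Z_p$, with $J_0$ trivial and with horizontal inclusions $\vphi^*J_{i-1}\subset J_i\subset E^{-h}\vphi^*J_{i-1}$. We can lengthen a chain by repeating $J_0$, and so we can form direct sums of chains. We use the following remark twice. If $U$ is free over $\mfS$ and $U\subset Y\subset E^{-h}U$ is such that $E^{-h}U/Y$ has no $p$-torsion, then this quotient has projective dimension $\le 1$, and so $Y$ is free.

\begin{proposition}
\label{univ}
There exist a chain $J_0,\dots,J_n$ of height $\le r-1$ and an element $s$ of $U:=\vphi^*J_n$ with the following properties for $0\le j\le r$.

\noindent
$(1)$ The module $U_j:=U+\cD E^{-j}s$ is a crystal.

\noindent
$(2)$ Put $Q_j=U_j/U$. For any crystal $X$ over any $R$ and any $y\in E^{-j}\vphi^*X/\vphi^*X$, there is a unique $\cD$-linear map $Q_j\to E^{-j}\vphi^*X/\vphi^*X$ sending $E^{-j}s$ to $y$.

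\noindent
$(3)$ The kernel of $E^{r-1}$ on $Q_r$ is $I\cdot E^{-r}s$, and the quotient of $Q_r$ by it is isomorphic to $\cO_K$.
\end{proposition}

\begin{proof}
Let $\cC_h\subset B$ be the set of coefficients of elements of last terms of chains of height $\le h$. It is an $A$-module. Every element of $A\vphi(\cC_h)$ is a coefficient of an element of $\vphi^*J_n$ for some such chain.

We claim that $B_h\subset\cC_h$. This is clear for $h=0$. Let $h\ge 1$ and $b\in B_h$. By Lemma \ref{ring} (1) and induction, $E(v)^hb=(\ell\otimes 1)\e(x)$ for some chain of height $\le h-1$, some $x\in\vphi^*J_n$ and some $\ell\in(\vphi^*J_n)^\vee$. Put $y=E^{-h}x$. Then $(\ell\otimes 1)\e(y)=b$, and hence $\ell(dy)=d(b)\in\mfS$ for all $d\in\cD$. Let $J_{n+1}$ be the $p$-saturation of $\vphi^*J_n+\cD y$ in $E^{-h}\vphi^*J_n$. It is free and $\cD$-stable, and $\ell$ maps it into $\mfS[1/p]\cap E^{-h}\mfS=\mfS$. Thus $b\in\cC_h$, as claimed.

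By the claim and Lemma \ref{ring}, $P_r$ is the image of $A\vphi(\cC_{r-1})$, and it is finitely generated. Taking a direct sum, we find a chain of height $\le r-1$ and one element $s\in U$ whose coefficients map onto $P_r$, hence onto every $P_j$ with $j\le r$.

Identify $E^{-j}U/U$ with $\Hom_{\mfS}(U^\vee,\mfS/E^j)$. Then $d(E^{-j}s)$ is the composite of the surjection
\[
U^\vee\to\eta^jP_j,\qquad \ell\mapsto\eta^j(\ell\otimes 1)\e(s),
\]
with the map $\eta^jP_j\to\mfS/E^j$ induced by $d$. So if $d(E^{-j}s)\in U$, then $d$ kills $\eta^jP_j$, and hence it kills $E^{-j}\vphi^*X/\vphi^*X$ for every $X$. This proves (2).

On $\mfS/E^j$-modules the functors $\Hom_{\mfS}(-,\mfS/E^j)$ and $\Hom_W(-,W)$ are isomorphic. By Lemma \ref{ring} (2), every $\mfS$-linear map $\eta^jP_j\to\mfS/E^j$ therefore extends to $B/E^j$. The extension lifts to an element of $\cD$, since $B$ is topologically free. Thus $Q_j=\Hom_{\mfS}(\eta^jP_j,\mfS/E^j)$. This is $p$-saturated in $E^{-j}U/U$, which proves (1). Since $P_1\ne 0$ we have $s\notin EU$, and (3) follows from \eqref{char}.
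\end{proof}

We fix such a chain and such an element $s$, and put $J=\bigoplus_iJ_i$. We keep the same notation for base changes to $R$.

\begin{definition}
A {\it system} $g$ over $R$ consists of integers $j_1,\dots,j_l\in\{r-1,r\}$ and an arbitrary $l\times l$ matrix $(g_{ab})$ over $\mfS_R$. A {\it solution} of $g$ in an $F$-crystal $M$ over $R$, or over $\F_p$, is a tuple $(m_a)\in M^l$ such that
\[
E^{j_a}m_a=\sum_bg_{ab}\vphi(m_b)\qquad(1\le a\le l).
\]
It is {\it generating} if the $m_a$ generate $M$.
\end{definition}

We first attach to $g$ an object of infinite rank. A {\it pointed crystal} is a crystal $X$ with elements $x_1,\dots,x_l$. Given one, put $y_a=E^{-j_a}\sum_bg_{ab}\vphi(x_b)$. Proposition \ref{univ} (2) gives a map $h\colon\bigoplus_aQ_{j_a}\to E^{-r}\vphi^*X/\vphi^*X$, linear over $\cD$ and $R$, with $h(E^{-j_a}s_a)=y_a$. Here $s_a$ is the element $s$ of the $a$-th summand. Put
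\[
X^+=\Bigl\{(z,y)\in\bigoplus_aU_{j_a}\oplus E^{-r}\vphi^*X\ ;\ y\equiv h(z)\bmod\vphi^*X\Bigr\},
\qquad x_a^+=(E^{-j_a}s_a,\,y_a).
\]
The module $X^+$ is $\cD$-stable, and it is an extension of $\bigoplus_aU_{j_a}$ by $\vphi^*X$. So it is a pointed crystal. It contains $U^l\oplus\vphi^*X$ with quotient $\bigoplus_aQ_{j_a}$. The construction is functorial and commutes with change of $R$.

Put $X_0=0$ and $X_{i+1}=X_i^+$. The map $X_1\to X_0$ induces surjections $X_{i+1}\to X_i$. We define
\[
N=N(g)=J^l\oplus\varprojlim X_i .
\]
It is a product of copies of $\mfS_R$, and it contains elements $x_a$. The inclusions $\vphi^*J_{i-1}\subset J_i$ and $U^l\oplus\vphi^*X_i\subset X_{i+1}$ define a horizontal Frobenius on $N$, which is nilpotent on each $J^l\oplus X_i$. In $N$ we have
\[
E^{j_a}x_a=s_a+\sum_bg_{ab}\vphi(x_b),
\]
and there is an exact sequence
\begin{equation}
\label{Z}
0\to J_0^l\oplus\vphi^*N\to N\to Z\to 0,\qquad
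Z=\bigoplus_aQ_{j_a}\oplus\bigoplus_{i\ge 1}(J_i/\vphi^*J_{i-1})^l .
\end{equation}

\begin{lemma}
\label{map}
A solution $(m_a)$ of $g$ in a nilpotent $F$-crystal $M$ defines a continuous horizontal map $f\colon N\to M$ which commutes with $\vphi$, kills $J^l$ and sends $x_a$ to $m_a$. It is functorial in $M$ and compatible with reduction modulo $p$.
\end{lemma}

\begin{proof}
We may suppose that $g$ and $M$ are over the same $R$. Let $M_0$ be $M$ pointed by the $m_a$, and put $M_{i+1}=M_i^+$. The second projection $M_1\to E^{-r}\vphi^*M$ sends $m_a^+$ to $m_a$, so it is a map of pointed crystals $M_1\to M_0$. It kills $U^l$ and is the inclusion on $\vphi^*M$. By functoriality we obtain maps $M_{i+1}\to M_i$, and composites $f_i\colon M_i\to M$. The map $f_{i+1}$ kills $U^l$ and equals $\vphi^*f_i$ on $\vphi^*M_i$.

The map $M_0\to X_0$ induces surjections $M_i\to X_i$ with kernel $(\vphi^*)^iM$. So $f_i$ induces a map $X_i\to M/(\vphi^*)^iM$. Since $M$ is nilpotent, these maps converge to a map $\varprojlim X_i\to M$. We extend it by zero on $J^l$.
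\end{proof}

By \eqref{Z}, $N$ fails to have finite height only because of the summand $J_0^l$. We repair this by identifying a basis of $J_0^l$ with elements of $\vphi^L(N)$ for a large $L$. This imitates the classical way of obtaining a formal group of finite height by adding a high power of Frobenius to the relations of a Dieudonn\'e module.

Let $z_1,\dots,z_\rho$ be a horizontal basis of $J_0^l$, and put $\bar N=N/\mfm N$. The module $Z$ is presented by a square matrix. So \eqref{Z} shows that $\vphi$ has finite kernel and cokernel on $\bar N$, with $\dim\mathrm{coker}-\dim\ker=\rho$. Hence $\bar N$ is a finitely generated module of rank $\rho$ over the skew power series ring $k[\![\vphi]\!]$.

We call $\beta=(\beta_i)\in(N/uN)^\rho$ a {\it frame} if its image is a basis of $k(\!(\vphi)\!)\otimes\bar N$. In the situation of Lemma \ref{map}, we say that $\beta$ {\it vanishes in $M$} if $f(\beta_i)=0$ in $M/uM$ for all $i$. For $R=\Z_p$ such frames exist, because the kernel of $N/uN\to M/uM$ has image of finite codimension in $\bar N$.

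From now on, $L$ denotes a sufficiently large multiple of $[k:\F_p]$. The skew field $k(\!(\vphi)\!)$ is finite over its centre, and the $\vphi^L$ are distinct central elements. A matrix over $k(\!(\vphi)\!)$ has only finitely many central eigenvalues. So, for a given frame and large $L$,
\begin{equation}
\label{basis}
\text{the elements $z_i-\vphi^L(\beta_i)$ form a basis of $k(\!(\vphi)\!)\otimes\bar N$.}
\end{equation}

The following is the key result for our proof of Theorem \ref{Conn}.

\begin{proposition}
\label{key}
Let $g$ be a system over $R=\Z_p$ or $\Z_p[\![t]\!]$, and $\beta$ a frame. For large $L$ there is a nilpotent $F$-crystal $F=F(g,\beta,L)$ over $R$ of height $\le r$, whose formation commutes with the specializations $t\mapsto t_0\in p\Z_p$. For $R=\Z_p$ it has the following properties.

\noindent
$(1)$ The multiplicity of the weight $r$ in $V(F)$ is the number of $a$ with $j_a=r$.

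\noindent
$(2)$ Let $(m_a)$ be a generating solution of $g$ in a nilpotent lattice or mod $p$ $F$-crystal $M$, and suppose that $\beta$ vanishes in $M$. Then there is a surjection of $F$-crystals $F\to M$. It maps $F^-$ into $M^\circ+\sum_{j_a=r-1}\mfS m_a$.

\noindent
$(3)$ Suppose that $g_{ab}=0$ for $a\le l'<b$, and let $g'$ and $g''$ be the two diagonal blocks. Then there is an exact sequence $0\to N(g')\to N(g)\to N(g'')\to 0$. If $\beta$ consists of a frame $\beta'$ for $g'$ and lifts of a frame $\beta''$ for $g''$, then $F$ is an extension of $F(g'',\beta'',L)$ by $F(g',\beta',L)$.
\end{proposition}

\begin{proof}
We construct $F$ over a smaller disc, on which $\vphi^L(\beta_i)$ has a horizontal lift, and then descend. We use the rings $\mfS\subset\mfS''\subset\mfS'\subset W[1/p][\![u]\!]$ of the appendix.

Putting $v=0$ sends $\xi$ to $u/E(0)$. It sends $\delta^i(\xi)$ to $u^{p^i}$ times a constant of valuation $-(1+p+\dots+p^i)\ge-2p^i$. So it defines a ring map $B\to W[\![u/p^2]\!]$. For large $L$, $\vphi^{L-1}$ maps $W[\![u/p^2]\!]$ into $\mfS''$. Define
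\[
\sigma_L\colon N/uN\to N\ho\mfS'',\qquad \sigma_L(x)=\vphi^L\bigl(\e(x)|_{v=0}\bigr).
\]
The element $\sigma_L(x)$ lies in the image of $\vphi$ on $N\ho\mfS''$, and its image in $\bar N$ is $\vphi^L(x)$.

Moreover, $\sigma_L(x)$ is horizontal in $N\ho\mfS'$. It suffices to check this in each $J^l\oplus X_i$. There the horizontal elements $\vphi^n(z_1),\dots,\vphi^n(z_\rho)$, $n\ge 0$, span a submodule whose cokernel is killed by a product of Frobenius twists of $E$. So some multiple $p^cx$ is represented by a horizontal element $x'$. Then $p^c\sigma_L(x)=\vphi^L(x')$ is horizontal, and $B'_R$ has no $p$-torsion.

Put $c_i=z_i-\sigma_L(\beta_i)$. The elements $\vphi^n(c_i)$ tend to zero. By \eqref{basis}, their images form a topological basis of a closed subspace of finite codimension in $\bar N$. By Nakayama's lemma for compact modules, they can be completed by finitely many elements to a topological basis of $N\ho\mfS''$. So the quotient of $N\ho\mfS''$ by their closed span is finite free over $\mfS''_R$.

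Let $F'$ be the base change of this quotient to $\mfS'_R$. It inherits a Frobenius, which is nilpotent modulo the maximal ideal. It inherits a descent datum, since the $\vphi^n(c_i)$ are horizontal. As $c_i\equiv z_i$ modulo the image of Frobenius, \eqref{Z} gives
\[
F'/\vphi^*F'=Z\otimes_{\mfS_R}\mfS'_R,
\]
which is killed by $E^r$. By Proposition \ref{descent} (1) and (2), $F'$ descends to a unique $F$-crystal $F$. The uniqueness gives the compatibility with specialization.

Now let $R=\Z_p$. Base change along the map $\mfS'\to\mfS/E^r$ of the appendix gives $F/\vphi^*F=Z$. So $F^-/\vphi^*F$ is the kernel of $E^{r-1}$ on $Z$. All summands of $Z$ other than the $Q_r$ are killed by $E^{r-1}$. Hence (1) follows from Proposition \ref{univ} (3) and (A).

In (2), the map $f$ of Lemma \ref{map} kills $z_i$. It kills $\sigma_L(\beta_i)$ too, since it commutes with $\e$ and $\vphi$ and $\beta$ vanishes in $M$. So it induces a surjection $F'\to M\otimes\mfS'$. By Proposition \ref{descent} (1) or (3) we obtain a surjection $F\to M$ which induces the same map $Z\to M/\vphi^*M$ as $f$ does. By Proposition \ref{univ} (3), the image of $F^-$ lies in the sum of $\vphi^*M$, the $Im_a$ with $j_a=r$, and the $\cD m_a$ with $j_a=r-1$. Since $\cD=I+\mfS$, this proves (2).

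In (3), induction on $i$ gives exact sequences $0\to X_i(g')\to X_i(g)\to X_i(g'')\to 0$, compatible with the points. This gives the sequence for $N$. The elements $c_i$ for $g$ consist of those for $g'$ and lifts of those for $g''$. So the three quotients form an exact sequence over $\mfS'$. The maps descend by Proposition \ref{descent} (1). The descended complex of finite free modules is exact modulo $\mfm$, hence exact.
\end{proof}

\section{Proof of Theorems \ref{Main} and \ref{Conn}}

We call a crystalline representation with weights in $[0,r]$ {\it good} if it satisfies the conclusion of Theorem \ref{Conn}. We call a lattice $H$ good if $V(H)$ is. Diagonal representations are good. Goodness is preserved by $\sim$, by direct sums and by passing to direct summands.

\begin{lemma}
\label{good}
$(1)$ Let $0\to V_1\to V\to V_2\to 0$ be an exact sequence of crystalline representations with weights in $[0,r]$. Then $V$ is good if and only if $V_1$ and $V_2$ are.

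\noindent
$(2)$ If $V$ becomes good over a finite unramified extension $K'$ of $K$, then $V$ is good.
\end{lemma}

\begin{proof}
(1) Write a stable lattice of $V$ in block triangular form, and multiply the off-diagonal block by $t$. This family shows that $V\sim V_1\oplus V_2$.

(2) Induction from $K'$ to $K$ preserves crystalline representations, families and diagonal representations. Moreover $V$ is a summand of the representation induced from $V|_{G_{K'}}$.
\end{proof}

We prove Theorem \ref{Conn} for all $K$ by induction on $r$. If $r=0$, then $V$ is unramified and its semisimplification is diagonal. From now on we suppose that $r\ge 1$ and that the theorem holds for $r-1$. By Lemma \ref{good} (2) we may also suppose that $[k:\F_p]$ is even.

\begin{lemma}
\label{pres}
Let $H$ be a good nilpotent lattice. There exist a system $g$ over $\Z_p$, a generating solution $(h_a)$ in $H$, and a frame $\beta$ vanishing in $H$, such that $F(g,\beta,L)$ is good for all large $L$. We have $h_a\in H^-$ whenever $j_a=r-1$.
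\end{lemma}

\begin{proof}
Take for the $h_a$ lifts of an $\cO_K$-basis of $H/H^-$, with $j_a=r$, together with generators of $H^-$, with $j_a=r-1$. Then $E^{j_a}h_a\in\vphi^*H$, so $(h_a)$ solves some system $g$. Let $\beta$ be any frame vanishing in $H$. By Proposition \ref{key} (1), (2) and (A), $V(H)$ is a subrepresentation of $V(F)$, and the weight $r$ has the same multiplicity in both. So $V(F)/V(H)$ has weights in $[0,r-1]$, and it is good by induction. Now apply Lemma \ref{good} (1).
\end{proof}

Let $M$ be a nilpotent mod $p$ $F$-crystal. We call an $\mfS$-submodule $M_1$ {\it admissible} if $M^\circ\subset M_1\subset M^-$. We say that the pair $(M,M_1)$ is {\it covered} if there is a surjection $H\to M$ from a good nilpotent lattice which maps $H^-$ into $M_1$. For any surjection from a lattice $H$, the image of $H^-$ is admissible.

\begin{lemma}
\label{ext}
Let $0\to M'\to M\to M''\to 0$ be an exact sequence of nilpotent mod $p$ $F$-crystals. Let $M_1'$, $M_1$, $M_1''$ be admissible submodules such that $M_1'\subset M_1$ and $M_1$ maps onto $M_1''$. If $(M',M_1')$ and $(M'',M_1'')$ are covered, so is $(M,M_1)$.
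\end{lemma}

\begin{proof}
Apply Lemma \ref{pres} to the two covering lattices. We obtain systems $g',g''$, generating solutions $(m_a')$ in $M'$ and $(m_a'')$ in $M''$, and frames $\beta',\beta''$ vanishing in $M'$ and $M''$. Lift $m_a''$ to $m_a\in M$, with $m_a\in M_1$ if $j_a=r-1$. Then $E^{j_a}m_a-\sum_bg''_{ab}\vphi(m_b)$ lies in $\vphi^*M$ and maps to zero in $\vphi^*M''$. So it is a combination of the $\vphi(m_b')$.

Thus the $m_a'$ and the $m_a$ form a generating solution in $M$ of a system $g$ as in Proposition \ref{key} (3). Lift $\beta''$ to $N(g)/uN(g)$. The images of the lifts in $M/uM$ lie in $M'/uM'$. Since $N(g')\to M'$ is surjective, we can change the lifts so that these images are zero. Together with $\beta'$ they form a frame $\beta$ vanishing in $M$. By Proposition \ref{key} (3) and Lemma \ref{good} (1), $F(g,\beta,L)$ is good. By Proposition \ref{key} (2), it covers $(M,M_1)$.
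\end{proof}

The next two lemmas allow us to shrink $M_1$.

\begin{lemma}
\label{aux}
Suppose that $M^\circ\ne M^-$ for some mod $p$ $F$-crystal $M$. Then there is a covered pair $(Y,Y_1)$ such that $Y$ has height $\le r-1$ and $Y/Y_1\simeq k$.
\end{lemma}

\begin{proof}
The module $M^-/M^\circ$, on which $\cD$ acts through $\chi_r$, is a subquotient of $E^{1-r}\vphi^*M/\vphi^*M$. By \eqref{char}, $\chi_r\equiv\chi_j$ modulo $\pi$ for some $1\le j\le r-1$. In particular $r\ge 2$, and $\eta^{r-j}=1$ in $B/(p,u)$. If $e=1$, then $\eta=1+\xi$, and $1,\xi,\dots,\xi^{p-1}$ are linearly independent in $B/(p,u)$. So $r>p$ in that case.

If $Y$ has height $\le r-1$, then $Y^-=Y$, and every submodule containing an admissible one is admissible. So it suffices to find such a $Y$ and a surjection $\Gamma\to Y$ from a good nilpotent lattice such that $\Gamma^-$ does not map onto $Y$. We use the notation of (D).

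Suppose $e\ge 2$. Let $\Gamma$ be the lattice \eqref{rankone} for which the integers $h_\kappa$ above each $\tau$ are $r,\ r-2,\ r-1,\dots,r-1$. Put $Y=\Gamma/\varpi\Gamma$. Its Frobenius is given by $u^{e(r-1)}$ up to units, so it is nilpotent of height $\le r-1$. The quotient of $Y$ by the image of $\Gamma^-$ is $(\Gamma/\Gamma^-)/\varpi$, which is non-zero by (A).

Suppose $e=1$, so that $r>p$. Let $\Gamma$ be free over $\mfS\otimes\cO$ with basis $m_0,m_1$, and $Y$ free over $\mfS\otimes\F$ with basis $y$, where
\[
\vphi(m_1)=E^rm_0,\qquad\vphi(m_0)=E^{r-p-1}m_1,\qquad\vphi(y)=u^{r-p}y .
\]
Since $[k:\F_p]$ is even, $\Gamma$ is a direct sum of two lattices of the form \eqref{rankone}. Also $Y$ is the reduction of such a lattice. All of these are nilpotent. The surjection given by $m_0\mapsto y$, $m_1\mapsto uy$ commutes with $\vphi$, and it is horizontal by (C). The module $\Gamma^-$ is generated by $Em_0$ and $m_1$, so it maps into $uY$.
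\end{proof}

\begin{lemma}
\label{shrink}
If $(M,M_1)$ is covered for some admissible $M_1$, then $(M,M^\circ)$ is covered.
\end{lemma}

\begin{proof}
Suppose $M_1\ne M^\circ$. Choose a surjective $\mfS$-linear map $\ell\colon M_1\to k$ which kills $M^\circ$. By induction on the length of $M_1/M^\circ$, it suffices to cover $(M,\ker\ell)$. Take $(Y,Y_1)$ as in Lemma \ref{aux}, and let $\ell'\colon Y\to k$ have kernel $Y_1$. The submodule
\[
S=\{(m,y)\in M_1\oplus Y\ ;\ \ell(m)=\ell'(y)\}
\]
of $M\oplus Y$ is admissible. It contains $Y_1$ and maps onto $M_1$. By Lemma \ref{ext}, the pair $(M\oplus Y,S)$ is covered, say by $H$.

Let $H_1$ be the kernel of $H\to Y$. It is $\cD$-stable, and it is free because $Y$ has projective dimension one over $\mfS$. Since $\vphi^*Y\to Y$ is injective, we have $\vphi^*H_1=H_1\cap\vphi^*H$. So $H_1$ is a lattice of height $\le r$. As $pH\subset H_1\subset H$, it is good and nilpotent. It maps onto $M\oplus 0$, and $H_1^-$ maps into $S\cap(M\oplus 0)=\ker\ell$.
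\end{proof}

\begin{proof}[Proof of Theorem \ref{Conn}]
By Lemma \ref{good} (1) we may suppose that $V$ is irreducible and not unramified. Write $V=V(M)$ for a lattice $M$. The slope zero part of the filtered $\vphi$-module $(M/uM)[1/p]$ is a weakly admissible subobject, and it corresponds to an unramified quotient of $V$. So it is zero, and $M$ is nilpotent.

Now replace $K$ by a finite unramified extension, and $M$ by $M\otimes_{\Z_p}W(\F)$ with $\F$ as in (D) sufficiently large. We may then suppose that the representation attached to $\bar M=M/pM$ has a full flag over $\F$. By Theorem \ref{BSK} (2) we obtain a filtration of $\bar M[1/u]$. Intersecting it with $\bar M$, we obtain a filtration whose graded pieces $G$ are nilpotent mod $p$ $F$-crystals of height $\le r$, free of rank one over $\mfS\otimes\F$.

In a suitable basis the Frobenius of $G$ is $\vphi(y_{\tau\circ\vphi})=\bar c_\tau u^{a_\tau}y_\tau$, with $\bar c_\tau\in\F^\times$ and $0\le a_\tau\le er$. Write each $a_\tau$ as a sum of $e$ integers in $[0,r]$. Then $G$ is the reduction modulo $\varpi$ of a lattice \eqref{rankone}, as a $\vphi$-module and hence, by (C), as an $F$-crystal. This lattice is good and nilpotent. By Lemma \ref{shrink}, $(G,G^\circ)$ is covered. By Lemma \ref{ext} and induction along the filtration, $(\bar M,\bar M^\circ)$ is covered.

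Apply Lemma \ref{pres} to a covering lattice. We obtain a system $g_0$, a generating solution $(\bar m_a)$ in $\bar M$ with $\bar m_a\in\bar M^\circ$ if $j_a=r-1$, and a frame $\beta_0$ vanishing in $\bar M$, such that $F(g_0,\beta_0,L)$ is good for all large $L$. Lift $\bar m_a$ to $m_a\in M$, with $m_a\in M^\circ$ if $j_a=r-1$. The $m_a$ generate $M$, and
\[
E^{j_a}m_a-\sum_b(g_0)_{ab}\vphi(m_b)\in\vphi^*M\cap pM=p\,\vphi^*M .
\]
So $(m_a)$ is a solution of a system $g_1=g_0+pg'$ with the same $j_a$.

We have $N(g_0)/p=N(g_1)/p$, compatibly with the maps to $\bar M$. Since $N(g_1)\to M$ is surjective, there is a frame $\beta_1$ for $g_1$ which is congruent to $\beta_0$ modulo $p$ and vanishes in $M$. Consider the system $g=g_0+tg'$ over $\Z_p[\![t]\!]$. Evaluation at $t=0$ and $t=p$ maps $\Z_p[\![t]\!]$ onto $\Z_p\times_{\F_p}\Z_p$. So there is a frame $\beta$ for $g$ which specializes to $\beta_0$ and $\beta_1$. Applying (B) to $F(g,\beta,L)$, we obtain
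\[
V(F(g_0,\beta_0,L))\sim V(F(g_1,\beta_1,L)).
\]
The left side is good. The right side contains $V(M)$, by Proposition \ref{key} (2). Hence $V(M)$ is good by Lemma \ref{good} (1).
\end{proof}

To deduce Theorem \ref{Main} we use the following results of Kisin. Let $R^\square$ be the framed deformation ring of a representation $G_K\to GL_n(\F_p)$. Then $R^\square[1/p]$ has a quotient $R^{\rm cr}$ with the following property: a map from $R^\square[1/p]$ to a finite $\Q_p$-algebra factors through $R^{\rm cr}$ if and only if the associated representation is crystalline with weights in $[0,r]$. The ring $R^{\rm cr}$ is regular (\cite{Ki2}, Corollary 2.6.2 and Theorem 3.3.8). Its completion at a $\Q_p$-point is the framed crystalline deformation ring of the corresponding $\Q_p$-representation (cf.\ \cite{Ki3}, Section 2.3).

\begin{proof}[Proof of Theorem \ref{Main}]
Put $\Omega=\Z_p[\![G_K]\!]$. Let $\mfa$ be the intersection of the annihilators in $\Omega$ of all triangular representations with weights in $[0,r]$. Consider the following property of a crystalline representation $V$ with weights in $[0,r]$:
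\begin{center}
$(\ast)$\quad $\mfa$ kills every crystalline deformation of $V$\\ over an Artinian local $\Q_p$-algebra with residue field $\Q_p$.
\end{center}
Such a deformation is a successive extension of copies of $V$. So diagonal representations satisfy $(\ast)$.

Let $x$ be a point of some $R^{\rm cr}$ which corresponds to $V$. Then $(\ast)$ says that the matrix entries of the elements of $\mfa$ in the universal representation vanish in the completed local ring at $x$. Since $R^{\rm cr}$ is regular, this holds if and only if they vanish on the connected component of $x$. A family defines a map $R^{\rm cr}\to\Z_p[\![t]\!][1/p]$, because the points $t\in p\Z_p$ are Zariski dense. So all its fibres lie on one component, and $(\ast)$ is invariant under $\sim$. By Theorem \ref{Conn}, $\mfa$ therefore kills every crystalline representation with weights in $[0,r]$.

Now let $T$ be torsion crystalline with weights in $[0,r]$. Its annihilator is an open ideal containing $\mfa$. The annihilators of triangular representations with weights in $[0,r]$ are closed ideals, and they are stable under finite intersections. Since $\Omega$ is compact, one of them, say that of $V_1$, kills $T$. Then $T$ is a quotient of a finite direct sum of copies of the image of $\Omega$ in $\mathrm{End}(V_1)$. With $G_K$ acting by left multiplication, this image is a lattice in a subrepresentation of a direct sum of copies of $V_1$. Such a subrepresentation is triangular with weights in $[0,r]$.
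\end{proof}

\section{Necessity of the intermediate weights: an example}

We show that the interval $[0,r]$ in our theorems cannot be replaced by the set of Hodge-Tate weights of the given representation. Let $\omega_f$ be a fundamental character of level $f$ of the inertia group of $\Q_p$.

\begin{proposition}
\label{Ex}
Let $p>2$, $K=\Q_p$ and $r=p+1$. There is a crystalline representation $V$ with Hodge-Tate weights in the set $\{0,r\}$ whose reduction modulo $p$ is not a quotient of a lattice in any triangular representation with weights in $\{0,r\}$. For this $V$, every $V'$ as in Theorem $\ref{Conn}$ has a weight strictly between $0$ and $r$. In particular $V'\ne 0$.
\end{proposition}

\begin{proof}
Take the two-dimensional crystalline representation $V_{p+2,a}$ with $0<v_p(a)<1/2$, and regard it as a $\Q_p$-representation $V$. Its weights are $0$ and $p+1$. By a computation of Berger and Breuil, inertia acts on the semisimplified reduction of $V_{p+2,a}$ by $\omega_2^2\oplus\omega_2^{2p}$ (\cite{Be}, Section 5.2). The relation $\sim$ preserves the Hodge-Tate weights and the semisimplified reduction. So it suffices to show that $\omega_2^2$ does not occur in the reduction of a diagonal representation with weights in $\{0,p+1\}$.

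Otherwise $\omega_2^2=\prod_{i=0}^{f-1}\omega_f^{h_ip^i}$ for some even $f$ and some $h_i\in\{0,p+1\}$, indexed by $\Z/f\Z$. Put $x_j=(p^f-1)^{-1}\sum_{i=0}^{f-1}h_{i-j}p^i$ and $c=2/(p^2-1)$. Then
\[
0\le x_j\le 2,\qquad x_{j+1}\in\{px_j,\ px_j-(p+1)\},\qquad x_0\equiv c\bmod\Z .
\]
Note that $pc<1$. If $x_0=1+c$, then $x_1$ is $p+pc$ or $pc-1$. If $x_0=c$, then $x_1=pc$, and $x_2$ is $2+c$ or $1-p+c$. None of these four values lies in $[0,2]$, which is a contradiction.
\end{proof}

Our method leaves the following open.

\begin{question}
Can the representation $V'$ in Theorem $\ref{Conn}$ be chosen to be diagonal as well?
\end{question}

\appendix

\section{Descent from a smaller disc}

Here we prove the descent statement used in Proposition \ref{key}. The successive approximation in (2) is of the kind used by Caruso and Liu \cite{CL} to compare Kisin modules with Breuil modules. The last step of (3) is the contraction argument of \cite{Oz}, Section 3.

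Let $r\ge 1$, and fix a multiple $\nu$ of $p$ with $\nu>2er$. Put $w=u^\nu/p$, so that $\vphi(w)=u^{(p-1)\nu}w$. Define complete local subrings of $W[1/p][\![u]\!]$ by
\[
\mfS'=\mfS[\![w]\!]=\Bigl\{\sum_nc_np^{-\lfloor n/\nu\rfloor}u^n\ ;\ c_n\in W\Bigr\},\qquad
\mfS''=\mfS[\![\vphi(w)]\!].
\]
We have $\mfS'/w=\mfS/u^\nu$. Write $u^{er}=E^r+ph$ with $h\in\mfS$. Then $w\mapsto u^{\nu-er}h$ defines a map of $\mfS$-algebras $\mfS'\to\mfS/E^r$, which sends $w$ into $(p)$. It follows that $\mfS\cap E^r\mfS'=E^r\mfS$. Clearly also $\mfS\cap u^a\mfS'=u^a\mfS$.

Put $B'=B\ho_{\mfS}\mfS'$, completed with respect to $(p,u,w)$. Since $v\in(p,u)B$ and $p\mid\nu$, we have $v^\nu/p\in wB+pB$. So $u\mapsto v$ extends to a second map $\mfS'\to B'$. The same holds for the triple coproduct. Hence we can speak of $F$-crystals over $\mfS'_R$, and an $F$-crystal $F$ over $R$ gives one, denoted by $F\otimes\mfS'$.

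\begin{proposition}
\label{descent}
Let $R=\Z_p$ or $\Z_p[\![t]\!]$.

\noindent
$(1)$ The functor $F\mapsto F\otimes\mfS'$ is fully faithful on $F$-crystals of height $\le r$.

\noindent
$(2)$ An $F$-crystal of height $\le r$ over $\mfS'_R$ lies in its essential image if, in some basis, the matrix of Frobenius has entries in $\mfS''_R$.

\noindent
$(3)$ Let $F$ be a lattice and $M$ a mod $p$ $F$-crystal. Then every morphism $F\otimes\mfS'\to M\otimes\mfS'$ is congruent modulo $(w,u^{er})$ to a morphism $F\to M$.
\end{proposition}

\begin{proof}
Let $(\Lambda,\Lambda')$ be $(\mfS_R,\mfS'_R)$ or $(B_R,B'_R)$. Every element of $\Lambda'$ is a power series in $w$ over $\Lambda$. Using a topological basis, we see that $E$ is not a zero divisor in $\Lambda'$, that $\Lambda\cap E^r\Lambda'=E^r\Lambda$, and that $\Lambda\cap u^a\Lambda'=u^a\Lambda$. The ring $\Lambda+E^rw\Lambda'$ contains $u^{er}w=E^rw+u^\nu h$, and hence $\vphi(w)/u$. Therefore
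\begin{equation}
\label{contr}
\vphi(u^aw\Lambda')\subset u^{a+1}(\Lambda+E^rw\Lambda')\qquad(a\ge 0).
\end{equation}

We claim that a matrix $X$ over $\Lambda'$ which satisfies $E^rX=P_1\vphi(X)P_2$, with $P_1$ and $P_2$ over $\Lambda$, has entries in $\Lambda$. Suppose that $X=X_a+u^awY$ with $X_a$ over $\Lambda$; this is possible for $a=0$. By \eqref{contr}, $E^rX=X^*+E^ru^{a+1}wY'$ with $X^*$ over $\Lambda$. Then $X^*$ is divisible by $E^r$ over $\Lambda$, and so $X=X_{a+1}+u^{a+1}wY'$ with $X_{a+1}$ over $\Lambda$. The $X_a$ converge $u$-adically over $\Lambda$ to $X$. This proves the claim. Applied to the matrix of a morphism, it gives (1).

(2) Take $\Lambda=\mfS_R$. Let $P$ be the matrix of Frobenius, and $P'$ the matrix over $\Lambda'$ with $P'P=E^r$. Suppose that $P=P_a+E^ru^awY$ with $P_a$ over $\Lambda$. This holds for $a=0$, since $\mfS''_R\subset\Lambda+E^rw\Lambda'$. Put $X=1-u^awYP'$, so that $XP=P_a$. A change of basis replaces $P$ by
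\[
XP\vphi(X)^{-1}=P_a\vphi(X^{-1}).
\]
By \eqref{contr}, this has the form $P_{a+1}+E^ru^{a+1}wY'$, with $P_{a+1}\equiv P_a$ modulo $u^{a+1}$. The changes of basis converge, and so we may suppose that $P$ has entries in $\Lambda$.

Let $C$ be the cokernel of $P$ over $\Lambda$. Since $C\otimes\Lambda'$ is killed by $E^r$ and $\Lambda'/w=\Lambda/u^\nu$, we have $E^rC\subset u^\nu C$. Nakayama's lemma gives $u^{er}C\subset pC$. In particular $\det P\not\equiv 0$ modulo $p$, so $C$ has no $p$-torsion. Thus $w=u^\nu/p$ acts on $C$, with $wC\subset uC$. This makes $C$ a quotient of $C\otimes\Lambda'$, and so $C$ is killed by $E^r$.

Finally, the matrix $X$ of the descent datum satisfies $XP(v)=P(u)\vphi(X)$. By the claim it has entries in $B_R$. The cocycle condition can be checked after extension to $\mfS'$, where it holds.

(3) Let $P_F$ and $P_M$ be the matrices of Frobenius on $F/p$ and $M$. Since $B'/(p,w)=B/(p,u^\nu)$, the given morphism induces a map $F\to M/u^\nu M$ which is compatible with $\vphi$ and $\e$. Lift its matrix to a matrix $X_0$ over $k[\![u]\!]$. The additive operator $X\mapsto P_M\vphi(X)P_F^{-1}$ fixes $X_0$ modulo $u^{\nu-er}$. It sends multiples of $u^a$ to multiples of $u^{pa-er}$, and $pa-er>a$ for $a\ge\nu-er$. So it has a fixed point $X\equiv X_0$ modulo $u^{\nu-er}$, which defines a map of $\vphi$-modules $F\to M$.

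The failure of this map to be horizontal is a matrix $\Delta$ over $B/p$. It is divisible by $u^{\nu-er}$ and satisfies $\Delta=P_M(u)\vphi(\Delta)P_F(v)^{-1}$. By the same estimate $\Delta$ is divisible by every power of $u$, and hence $\Delta=0$.
\end{proof}

\end{document}
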